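\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\reg}{\mathrm{reg}}
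\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\cont}{cont}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Cyclotomic Cherednik algebras and Mirkovi\'c--Vilonen cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bellamy identified the supports of Verma modules for the rational Cherednik algebra of the symmetric group at $t=0$ with Schubert cells. We extend his theorem to the groups $G(\ell,1,n)$, at every parameter that is non-zero on transpositions, so that the Calogero--Moser space may be singular. The supports are unions of Mirkovi\'c--Vilonen cycles, and the cycle of a Verma module is the expansion of a product of Pl\"ucker coordinates in the Mirkovi\'c--Vilonen basis. This determines the Calogero--Moser cellular characters. In types $\mathbf B$ and $\mathbf D$ they are Lusztig's constructible characters, as Bonnaf\'e and Rouquier predicted. Lacabanne's conjecture, that they are given by the canonical basis, holds for $\ell\le 2$ and fails for every $\ell\ge 3$.
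\end{abstract}

\maketitle

\section{Introduction}

At $t=0$, a Verma module for a rational Cherednik algebra is supported on a Lagrangian subvariety of the generalized Calogero--Moser space. For the symmetric group, Bellamy \cite[Theorem 1.1]{Be} proved that Wilson's map to the adelic Grassmannian carries each of these Lagrangians isomorphically onto a product of Schubert cells. His argument uses the smoothness of the Calogero--Moser space. For other groups this space is often singular. The supports may then be reducible, they may share components, and the components come with multiplicities. These multiplicities are the cellular characters of Bonnaf\'e and Rouquier \cite{BR}.

The aim of this article is to determine the supports and the multiplicities for the groups $G(\ell,1,n)$, with no smoothness hypothesis. We now state the results.

\subsection{The rational Cherednik algebra}

Let $W=G(\ell,1,n)$ act on $\h=\C^n$, and let $H$ be its rational Cherednik algebra at $t=0$. As in \cite{Be}, the parameter is assumed to be non-zero on transpositions. After rescaling, it is given by an arbitrary tuple $\bs=(s_1,\dots,s_\ell)\in\C^\ell$; see section \ref{sec:defn}. Let $Z$ be the centre of $H$, let $X_{\bs}=\Spec Z$, and let $\pi:X_{\bs}\to\h^*/W$ be the map defined by $\C[\h^*]^W\subset Z$.

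For $p\in\h^*$ with image $\bb\in\h^*/W$, and $\bl\in\Irr(W_p)$, the Verma module is $\Delta(p,\bl)=H\otimes_{\C[\h^*]\rtimes W_p}\bl$. Its support is denoted $\Omega_{\bb,\bl}\subset\pi^{-1}(\bb)$. Supports, fibres of $\pi$, and intersections in Grassmannians carry the reduced structure. Let $e\in\C W$ be the trivial idempotent. The \emph{cycle} of $\Delta(p,\bl)$ is $\sum_C m_C(\bl)\,C$, where $C$ runs over the irreducible components of $\pi^{-1}(\bb)$ and $m_C(\bl)$ is the length of $e\Delta(p,\bl)$ at the generic point of $C$. When $p=0$ we write $\Delta(\bl)$ and $\Omega_{\bl}$. In this case $\bl=(\lambda^{(1)},\dots,\lambda^{(\ell)})$ is a multipartition of $n$.

\subsection{The affine Grassmannian}\label{sec:introGr}

Choose an integer $N$ and a decomposition
\begin{equation}\label{eq:uk}
s_r=u_r+k_r,\qquad k_r\in\Z,\qquad 2n\le k_r\le N-n,
\end{equation}
such that $u_r=u_{r'}$ whenever $s_r-s_{r'}\in\Z$. From now on $t$ is a variable. Let $\Gr$ be the affine Grassmannian of lattices in $\C((t))^N$, and let $U^-\subset\GL_N$ be the lower unitriangular group. For $\mu\in\Z^N$ put $\Gr^\mu=\GL_N(\C[[t]])\,t^\mu$ and $S^\mu=U^-(\C((t)))\,t^\mu$.

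Let $\Lambda$ be dominant. By \cite{MV}, a non-empty intersection $\overline{\Gr^\Lambda}\cap S^\mu$ has pure dimension $\hgt(\Lambda-\mu)$. Its irreducible components $C$ will be called \emph{MV cycles}; we do not take closures. Their classes $[C]$ form the \emph{MV basis} of the irreducible $\mathfrak{gl}_N$-module $V(\Lambda)$.

For the fundamental weight $\omega_k$, the orbit $\Gr^{\omega_k}$ is an ordinary Grassmannian. Given a partition $\rho$ inside the $k\times(N-k)$ rectangle, let $\mu(k,\rho)\in\{0,1\}^N$ be the indicator vector of the set
$$
I(k,\rho)=\{k+\rho_j-j+1 \mid 1\le j\le k\}.
$$
Then $\Sch_{k,\rho}:=\Gr^{\omega_k}\cap S^{\mu(k,\rho)}$ is the Schubert cell of dimension $|\rho|$ labelled by $\rho$. Its class is the wedge product $\sfb_{k,\rho}\in\bigwedge^k\C^N$ of the standard basis vectors $\sfb_i$, $i\in I(k,\rho)$, taken in increasing order.

For each value $\zeta$ taken by the $u_r$, set $\Lambda_\zeta=\sum_{u_r=\zeta}\omega_{k_r}$. Define
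$$
\cY=\bigsqcup_{(\mu_\zeta)}\ \prod_\zeta\left(\overline{\Gr^{\Lambda_\zeta}}\cap S^{\mu_\zeta}\right),
\qquad\text{where}\quad \sum_\zeta\hgt(\Lambda_\zeta-\mu_\zeta)=n .
$$
Each component $C$ of $\cY$ has a class $[C]\in\bigotimes_\zeta V(\Lambda_\zeta)$. The Cartan product, that is, multiplication of Pl\"ucker coordinates, gives a surjection
$$
\sfm:\cF:=\bigotimes_{r=1}^{\ell}{\textstyle\bigwedge^{k_r}}\C^N\longrightarrow\bigotimes_\zeta V(\Lambda_\zeta).
$$
Given $\bl$, we always write $\rho^{(r)}$ for the transpose of $\lambda^{(r)}$, and we put $|\bl\rangle=\bigotimes_r\sfb_{k_r,\rho^{(r)}}\in\cF$.

\begin{thm}\label{thm:main}
For all $\ell$, $n$ and $\bs$ there is an explicit isomorphism of varieties
$$
\nu:\pi^{-1}(0)\stackrel{\sim}{\longrightarrow}\cY .
$$
Under this isomorphism, the cycle of $\Delta(\bl)$ is given by
\begin{equation}\label{eq:main}
\sfm|\bl\rangle=\sum_C m_C(\bl)\,[C].
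\end{equation}
Thus $\nu$ restricts to an isomorphism from $\Omega_{\bl}$ onto the union of the components that occur in $\sfm|\bl\rangle$. If $s_r-s_{r'}\notin\Z$ for all $r\ne r'$, this union is $\prod_r\Sch_{k_r,\rho^{(r)}}$ and the multiplicity is one.
\end{thm}

For general $p$ we have $W_p\simeq G(\ell,1,n_0)\times\s_{n_1}\times\dots\times\s_{n_m}$. An irreducible representation of $W_p$ is a tuple $\bl=(\bl_0,\lambda_1,\dots,\lambda_m)$.

\begin{cor}\label{cor:allp}
The variety $\Omega_{\bb,\bl}$ is the product of the variety $\Omega_{\bl_0}$, as described by Theorem \ref{thm:main}, with the Schubert cells labelled by $\lambda_1^t,\dots,\lambda_m^t$. The multiplicities of its components are those of $\Delta(\bl_0)$.
\end{cor}

For $\ell=1$ the map $\nu$ is Wilson's map (section \ref{sec:wilson}), and we recover \cite[Theorem 1.1]{Be}.

Theorem \ref{thm:main} is proved in section \ref{sec:proof}. We write down a Baker function with coefficients in $Z$ and bound the poles of this function and of its inverse. The result is a closed embedding into a semi-infinite orbit, which varies algebraically with $\bs$. For generic $\bs$ the bounds force the image to be a product of Schubert cells. Specializing $\bs$ then becomes the fusion of MV cycles, which Baumann, Kamnitzer and Knutson \cite{BKK} showed to compute the Cartan product.

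\subsection{Cellular characters}

The \emph{Calogero--Moser cellular characters} of $W$ are the characters $\Gamma_C=\sum_{\bl}m_C(\bl)\,\bl$, where $C$ is a component of $\pi^{-1}(0)$. Theorem \ref{thm:main} identifies them with the basis dual to the MV basis.

For Coxeter groups, Bonnaf\'e and Rouquier \cite{BR} conjectured that the $\Gamma_C$ are the characters of the Kazhdan--Lusztig left cells. For $\bs\in\Z^\ell$, Leclerc and Miyachi \cite{LM} defined \emph{constructible characters} of $G(\ell,1,n)$ by specializing a canonical basis at $q=1$. For $\ell=2$ these are Lusztig's constructible characters. Lacabanne \cite{La} conjectured that the cellular and the constructible characters coincide for all $\ell$. He proved this for $n=2$ and for asymptotic parameters. Jacon and Lacabanne \cite{JL} proved that in type $\mathbf B$ each constructible character is a sum of cellular characters. We find the exact range of $\ell$ in which the conjecture holds.

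\begin{thm}\label{thm:cellular}
Let $\bs\in\Z^\ell$.
\begin{enumerate}
\item If $\ell\le2$, then the cellular characters are exactly the constructible characters.
\item If $\ell\ge3$, $n\ge36$ and $s_1-2=s_2=s_3$, then some cellular character is not constructible. It is a sum of at least two constructible characters.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:BD}
For Weyl groups of type $\mathbf B_n$ with arbitrary positive parameters, and of type $\mathbf D_n$, the Calogero--Moser cellular characters are Lusztig's constructible characters. At equal parameters they are the characters of the Kazhdan--Lusztig left cells.
\end{cor}

These statements concern characters. We do not study the partition of $W$ into Calogero--Moser cells, and we do not claim that $36$ is the least possible rank.

\subsection{} For the cyclic Calogero--Moser space that occurs as a fixed component of Wilson's space, Finkelberg and Ginzburg \cite{FG} showed that $\pi^{-1}(0)$ is a disjoint union of products of Schubert cells. Bellamy \cite{End} showed, for any $W$, that a support contained in the smooth locus is an affine space. Our Baker function is modelled on Wilson's \cite{Wi}, and is related in spirit to the Darboux transformations of Bessel operators in \cite{BHY}. The appearance of the affine Grassmannian is suggested by the descriptions of $X_{\bs}$ and of affine Grassmannian slices as Coulomb branches \cite{KN,BFN}, although we make no use of them. The example in Theorem \ref{thm:cellular}(2) is adapted from the $\mathfrak{sl}_3$-web of Khovanov and Kuperberg \cite{KK} that is not dual canonical. A discrepancy between the MV basis and the dual canonical basis in type $\mathbf A$ was predicted in \cite{BKK}, from a different example.

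\section{Rational Cherednik algebras and the Calogero--Moser space}

In this section we attach Calogero--Moser matrices to $\pi^{-1}(0)$ and derive the identities that they satisfy. We shall need to vary $\bs$. So we work over a ring $R$, which is either $\C$ or a localization of $\C[\epsilon]$, and we take $\bs\in R^\ell$.

\subsection{The algebra}\label{sec:defn}

Let $y_1,\dots,y_n$ be the standard basis of $\h$ and $x_1,\dots,x_n$ the dual basis. Let $\eta$ be a primitive $\ell$th root of unity. Let $\gamma_i\in W$ multiply $x_i$ by $\eta$ and fix the other $x_j$. Write $\sigma_{ij}$ for the transpositions, $\sigma_i=\sigma_{i,i+1}$, and
$$
\varepsilon_{i,r}=\frac1\ell\sum_{m}\eta^{-rm}\gamma_i^m,\qquad
\sigma_{ij}^{(m)}=\sigma_{ij}\gamma_i^m\gamma_j^{-m},\qquad
\tau_{ij}=\frac1\ell\sum_m\sigma_{ij}^{(m)}=\sigma_{ij}\sum_r\varepsilon_{i,r}\varepsilon_{j,r}.
$$
Here $m$ and $r$ are read modulo $\ell$. The algebra $H$ is the quotient of $R\otimes T(\h\oplus\h^*)\rtimes W$ by the relations $[x_i,x_j]=[y_i,y_j]=0$ and
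\begin{equation}\label{eq:rel}
[y_j,x_i]=\frac1\ell\sum_m\eta^m\sigma_{ij}^{(m)}\quad(i\ne j),\qquad
[y_i,x_i]=\sum_r(s_r-s_{r+1})\varepsilon_{i,r}-\sum_{j\ne i}\tau_{ij}.
\end{equation}
For $\ell=1$ these are the relations used in \cite{Be}. We grade $H$ by $\deg x_i=1$, $\deg y_i=-1$ and $\deg W=0$.

We use the PBW theorem, the inclusions of $\C[\h]^W$ and $\C[\h^*]^W$ in $Z$, the finiteness of $H$ over $Z$, and the Satake isomorphism $Z\simeq eHe$. These are proved in \cite{EG}, and over the ring of parameters in \cite{BR}.

\subsection{Verma modules}

The module $e\Delta(\bl)=(R[\h]\otimes\bl)^W$ is free of rank $\dim\bl$ over $R[\h]^W$. The negative part $Z_{<0}$ of $Z$ annihilates $\Delta(\bl)$, because it annihilates the generating subspace $1\otimes\bl$.

\begin{lem}\label{lem:supp}
Let $R=\C$. The variety $\Omega_{\bb,\bl}$ has pure dimension $n$ and is the support of $e\Delta(p,\bl)$. Moreover, $\pi^{-1}(0)=\bigcup_{\bl}\Omega_{\bl}$.
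\end{lem}

\begin{proof}
Both $\Delta=\Delta(p,\bl)$ and $e\Delta$ are free of finite rank over $\C[\h]^W$. So every component of either support is finite and dominant over $\h/W$. Over $\h^{\reg}/W$ we have $\Delta=\C[\h]\cdot e\Delta$, hence the two supports agree. Each point of $\pi^{-1}(0)$ is the central character of a simple $H$-module. The $y_i$ act nilpotently on this module, so it is a quotient of some $\Delta(\bl)$.
\end{proof}

\subsection{Dunkl--Opdam elements}

Put
$$
z_i=x_iy_i+\sum_rs_r\varepsilon_{i,r}-\sum_{j<i}\tau_{ij},\qquad
z'=y_1x_1+\sum_rs_{r+1}\varepsilon_{1,r}=z_1-\sum_{j\ne1}\tau_{1j}.
$$
Since $x_1\varepsilon_{1,r}=\varepsilon_{1,r+1}x_1$ and $y_1\varepsilon_{1,r}=\varepsilon_{1,r-1}y_1$, we have
\begin{equation}\label{eq:zx}
z_1x_1=x_1z',\qquad y_1z_1=z'y_1 .
\end{equation}
We label $\Irr(W)$ so that $\lambda^{(r)}$ corresponds to the eigenvalue $\eta^r$ of the $\gamma_i$. Part (1) of the next lemma is due to Dunkl--Opdam \cite{DO} and Martino \cite{Ma}. We check it in our conventions.

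\begin{lem}\label{lem:DO}
\begin{enumerate}
\item The $z_i$ commute, and $\bchi(\theta)=\prod_i(\theta-z_i)$ belongs to $Z[\theta]$. It acts on $\Delta(\bl)$ by
$$
\chi_{\bl}(\theta)=\prod_r\prod_{b\in\rho^{(r)}}(\theta-s_r-\cont(b)).
$$
\item In $eHe[[\theta^{-1}]]$ we have $e+n\,e(\theta-z_1)^{-1}e=\bchi(\theta+1)\bchi(\theta)^{-1}e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each $z_j$ commutes with the $\gamma_i$, and with $\sigma_i$ if $j\ne i,i+1$. With $\kappa_i=\sum_r\varepsilon_{i,r}\varepsilon_{i+1,r}$, we have
\begin{equation}\label{eq:hecke}
\sigma_iz_i=z_{i+1}\sigma_i+\kappa_i,\qquad \sigma_iz_{i+1}=z_i\sigma_i-\kappa_i .
\end{equation}
Let $c$ be the cycle $i\mapsto i+1$. Then $cz_nc^{-1}=z'$, and $cz_{j-1}c^{-1}=z_j+\tau_{1j}$ for $j\ge2$. For $j\ge2$, the relations \eqref{eq:rel} give $x_j[y_j,x_1]=\tau_{1j}x_1$ and $[y_1,x_j]y_j=y_1\tau_{1j}$. Together with \eqref{eq:zx}, this yields
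$$
(x_1c)z_i=z_{i+1}(x_1c),\qquad (c^{-1}y_1)z_{i+1}=z_i(c^{-1}y_1),
$$
with subscripts modulo $n$. Hence $x_1y_1$, and therefore $z_1$, commutes with every $z_j$. As $x_1c$ is not a zero divisor, all the $z_i$ commute. Symmetric polynomials in the $z_i$ commute with $x_1c$ and $c^{-1}y_1$, and by \eqref{eq:hecke} with $W$. So they are central.

On $1\otimes\bl$, the element $z_i$ acts as the Jucys--Murphy element $\sum_rs_r\varepsilon_{i,r}-\sum_{j<i}\tau_{ij}$. On a Young basis vector with $i$ in the box $b$ of $\lambda^{(r)}$, its eigenvalue is $s_r-\cont(b)$. Transposition changes the sign of the content, which gives $\chi_{\bl}$.

(2) Let $T_i=(\theta-z_i)^{-1}$ and $\Pi_i=\prod_{j\le i}(1+T_j)$. By \eqref{eq:hecke}, $\sigma_iT_i=T_{i+1}(\sigma_i+T_i\kappa_i)$. Since $\Pi_{i-1}$ commutes with $\sigma_i$ and $\kappa_i$,
$$
eT_i\Pi_{i-1}e=e\sigma_iT_i\Pi_{i-1}e=eT_{i+1}\Pi_ie .
$$
Thus $e\Pi_ne=e+\sum_ieT_i\Pi_{i-1}e=e+n\,eT_1e$.
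\end{proof}

Fix $\bl$, and let $A_{\bl}$ be the quotient of $Z$ by the ideal generated by $Z_{<0}$ and the coefficients of $\bchi-\chi_{\bl}$. The action of $Z$ on $\Delta(\bl)$ factors through $A_{\bl}$. For $R=\C$, Lemma \ref{lem:supp} shows that $\pi^{-1}(0)$ is the disjoint union of the varieties $(\Spec A_{\bl})_{\mathrm{red}}$, one for each of the distinct polynomials $\chi_{\bl}$.

\subsection{Calogero--Moser matrices}

The following construction is a variant of that of Etingof and Ginzburg \cite[\S 11]{EG}. Let $W'\subset W$ be generated by all the $\gamma_i$ and by the permutations that fix $1$. Put
$$
M=He\otimes_ZA_{\bl},\qquad V=M^{W'},\qquad X=x_1^\ell,\qquad Y=y_1^\ell,\qquad z=z_1 .
$$
The elements $X,Y,z,z'$ commute with $W'$, so they act on $V$. We have $eM=A_{\bl}$. Let $v:eM\to V$ be the inclusion and let $w:V\to eM$ be multiplication by $ne$.

If $h$ is a word in $X,Y,z,z'$, then $whv\in A_{\bl}$ is the image of $n\,ehe$. In particular,
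\begin{equation}\label{eq:vanish}
whv=0\quad\text{if }\deg h<0 .
\end{equation}

\begin{lem}\label{lem:gen}
The $R$-algebra $A_{\bl}$ is generated by the elements $wz^bX^av$ with $1\le a\le n$ and $b\ge0$.
\end{lem}

\begin{proof}
The ring $\C[\h\oplus\h^*]^W$ consists of the symmetric polynomials in the $n$ triples $(x_i^\ell,y_i^\ell,x_iy_i)$. By Weyl's theorem, it is generated by the power sums of monomials of degree at most $n$ in such a triple. Each of these is the PBW symbol of an element $n\,ez^bX^ae$ or $n\,ez^bY^ae$ with $0\le a\le n$. Hence these elements generate $eHe$. Those involving $Y$ vanish in $A_{\bl}$. Those with $a=0$ become scalars, by Lemma \ref{lem:DO}(2).
\end{proof}

Let $f(\theta)=\prod_r(\theta-s_r)$.

\begin{lem}\label{lem:CM}
As operators on $V$,
$$
z'=z+1-vw,\quad zX=Xz',\quad Yz=z'Y,\quad XY=f(z),\quad YX=f(z'),\quad Y^n=0 .
$$
\end{lem}

\begin{proof}
On $V$ we have $\sum_{j\ne1}\tau_{1j}=\sum_{j\ne1}\sigma_{1j}=ne-1$. This gives the first identity. For $0<m<\ell$, each $\tau_{1j}$ kills $x_1^mV$ and $y_1^mV$, so $z=z'$ on these spaces. The second and third identities now follow from \eqref{eq:zx}. For the same reason, $zy_1^{m-1}=y_1^{m-1}z$ and $z'x_1^{m-1}=x_1^{m-1}z'$ on $V$ when $1\le m\le\ell$. Therefore, on $V$,
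$$
x_1^my_1^m=x_1^{m-1}y_1^{m-1}(z-s_{1-m}),\qquad y_1^mx_1^m=y_1^{m-1}x_1^{m-1}(z'-s_m).
$$
This proves the next two identities. Finally, $\prod_i(Y-y_i^\ell)=0$, and the elementary symmetric polynomials in the $y_i^\ell$ lie in $Z_{<0}$.
\end{proof}

\begin{prop}\label{prop:key}
For all $a\ge0$,
$$
X^aY^av=\prod_{j=0}^{a-1}f(z-j)\,v,\qquad wY^aX^a=w\prod_{j=0}^{a-1}f(z'+j).
$$
Both sides of each identity vanish when $a=n$.
\end{prop}

\begin{proof}
Let $g$ be a polynomial and $a\ge1$. By \eqref{eq:vanish} and the relation $z'=z+1-vw$,
$$
g(z')Y^av=g(z+1)Y^av,\qquad wY^ag(z)=wY^ag(z'-1).
$$
Since $Yz=z'Y$, induction gives $Y^ag(z)v=g(z+a)Y^av$ and $wg(z')Y^a=wY^ag(z'-a)$ for all $a\ge0$. Hence
\begin{align*}
X^{a+1}Y^{a+1}g(z)v&=X^af(z)Y^ag(z)v=X^aY^af(z-a)g(z)v,\\
wg(z')Y^{a+1}X^{a+1}&=wg(z')Y^af(z')X^a=wg(z')f(z'+a)Y^aX^a .
\end{align*}
The identities follow by iteration. The last claim holds because $Y^n=0$.
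\end{proof}

\section{Factorization}

We deduce Corollary \ref{cor:allp} from Theorem \ref{thm:main}, using the factorization of \cite[\S5]{End}.

Let $H_p$ be the rational Cherednik algebra of $(W_p,\h)$ with the restricted parameter. After rescaling generators, it is the tensor product of the algebras \eqref{eq:rel} for $G(\ell,1,n_0),\s_{n_1},\dots,\s_{n_m}$. Let $\widehat H$ be the completion of $H$ at the maximal ideal of $\bb$ in $\C[\h^*]^W$. Let $e_p\in\widehat H$ be the idempotent of the completion of $\C[\h^*]$ that corresponds to $p$. The theorem of Bezrukavnikov and Etingof \cite[Theorem 3.2]{BE} holds at $t=0$; see \cite[\S5]{End}. It says that $\widehat H$ is a matrix algebra over $e_p\widehat He_p$, and that $e_p\widehat He_p$ is isomorphic to the completion of $H_p$ at $p$. This isomorphism respects the subalgebra $\C[\h^*]\rtimes W_p$.

\begin{proof}[Proof of Corollary \ref{cor:allp}]
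The substitution $y\mapsto y-p(y)$ is an automorphism of $H_p$. Passing to centres therefore identifies $\pi^{-1}(\bb)$ with the product of the zero fibres of $\pi$ for the factors of $W_p$. The equivalence $M\mapsto e_pM$ takes $\Delta(p,\bl)$ to the corresponding Verma module for $H_p$, because both corepresent the functor $\Hom_{\C[\h^*]\rtimes W_p}(\bl,-)$. Also $eM\simeq(e_pM)^{W_p}$ as modules over the centre. So $e\Delta(p,\bl)$ becomes the external tensor product of $e\Delta(\bl_0),e\Delta(\lambda_1),\dots,e\Delta(\lambda_m)$. Now apply Theorem \ref{thm:main} to each factor.
\end{proof}

\section{The Baker function}

For $a\ge0$, define elements of $A_{\bl}[[\theta^{-1}]]$ by
$$
\phi_a(\theta)=\delta_{a,0}-w(\theta-z')^{-1}X^av,\qquad
\phi^*_a(\theta)=\delta_{a,0}+wX^a(\theta-1-z)^{-1}v .
$$
They are the coefficients of the Baker function and of its adjoint.

\begin{prop}\label{prop:baker}
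\begin{enumerate}
\item The series $\phi_a(\theta)\prod_{j=0}^{n-1}f(\theta+j)$ and $\phi^*_a(\theta)\prod_{j=1}^nf(\theta-j)$ are polynomials.
\item For all $c\ge0$, we have $\sum_{a+b=c}\phi_a(\theta)\phi_b^*(\theta-c)=\delta_{c,0}$.
\item We have
$$
\phi_0(\theta)=\frac{\chi_{\bl}(\theta-1)}{\chi_{\bl}(\theta)}=\prod_r\prod_{j=1}^n\frac{\theta-s_r-(\rho^{(r)}_j-j+1)}{\theta-s_r-(1-j)} .
$$
\item For $a\ge1$, the quotient $\psi_a=\phi_a/\phi_0$ equals $-w(\theta-1-z)^{-1}X^av$. The product $\chi_{\bl}(\theta-1)\psi_a(\theta)$ is a polynomial of degree less than $n$.
\end{enumerate}
\end{prop}

\begin{proof}
If $g$ is a polynomial with $wg(z')=0$, then $g(\theta)\,w(\theta-z')^{-1}$ is a polynomial in $\theta$. The same remark applies on the other side, with $v$ and $z+1$. So (1) follows from Proposition \ref{prop:key}.

For (2), adjoin to $\End(V)((\theta^{-1}))$ a power series variable $\xi$ that commutes with $\End(V)$ and satisfies $\theta\xi=\xi(\theta+1)$. Put
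$$
P=1-\xi X,\qquad Q=\theta-1-z,\qquad Q'=\theta-z'=Q+vw .
$$
The relation $zX=Xz'$ gives $Q\,\xi X=\xi X\,Q'$. Hence $PQ'-QP=vw$, and so
$$
(QP)^{-1}-(PQ')^{-1}=(PQ')^{-1}vw\,(QP)^{-1}.
$$
It follows that $\left(1-w(PQ')^{-1}v\right)\left(1+w(QP)^{-1}v\right)=1$. The two factors are $\sum_a\phi_a(\theta)\xi^a$ and $\sum_b\xi^b\phi^*_b(\theta)$. Comparing coefficients of $\xi^c$ gives (2).

Lemma \ref{lem:DO}(2) says that $\phi_0^*=\chi_{\bl}(\theta)/\chi_{\bl}(\theta-1)$, and $\phi_0\phi_0^*=1$ by (2). The product over each row of $\rho^{(r)}$ telescopes, which proves (3).

Finally, $wQ'^{-1}=(1-wQ'^{-1}v)\,wQ^{-1}=\phi_0\,wQ^{-1}$. This gives the formula for $\psi_a$. The last claim holds because $\bchi(z_1)=0$ in $H$, so that $\chi_{\bl}(z)=0$ on $V$.
\end{proof}

\section{Grassmannians}

\subsection{Families of semi-infinite orbits}

Let $u_1,\dots,u_\ell\in R$ and $\wp(t)=\prod_r(t-u_r)$. For an $R$-algebra $A$, let $\cO_A$ be the $\wp$-adic completion of $A[t]$, and let $\cK_A=\cO_A[\wp^{-1}]$. Every element of $\cK_A$ has a unique expansion $\sum_ma_m(t)\wp^m$ with $\deg a_m<\ell$. Its \emph{polar part} is the sum of the terms with $m<0$.

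For $\bmu=(\mu^{(1)},\dots,\mu^{(\ell)})$ with $\mu^{(r)}\in\Z^N$, put
$$
\cS^{\bmu}(A)=\Big\{\prod_r(t-u_r)^{\mu^{(r)}}\cdot g\,\cO_A^N\ \Big|\ g\in U^-(\cK_A)\Big\}.
$$
Each $g$ factors uniquely as $g^-h$, where $h\in U^-(\cO_A)$ and the entries of $g^-$ below the diagonal are polar. The coefficients of $g^-$ make $\cS^{\bmu}$ an increasing union of affine spaces over $R$. It is the family of semi-infinite orbits in the Beilinson--Drinfeld Grassmannian.

If $\wp$ is a product of coprime factors, then $\cS^{\bmu}$ is the corresponding product. In particular, for $R=\C$, the local coordinates $t-\zeta$ give
\begin{equation}\label{eq:fact}
\cS^{\bmu}=\prod_\zeta S^{\mu_\zeta},\qquad \mu_\zeta=\sum_{u_r=\zeta}\mu^{(r)} .
\end{equation}

\subsection{The MV basis}

Let $E_i,F_i$ be the Chevalley generators of $\mathfrak{sl}_N$, with divided powers $E_i^{(a)},F_i^{(a)}$, and let $\alpha_i$ be the simple roots. We use three results of Baumann, Kamnitzer and Knutson \cite[Theorem 1.3 and \S\S5--7]{BKK}.

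\begin{itemize}
\item[(MV1)] The MV basis is perfect. In particular, if $E_i^a[C]\ne0$ and $E_i^{a+1}[C]=0$, then $E_i^{(a)}[C]$ is a basis vector $[C']$, and $C$ is determined by $C'$, $i$ and $a$.
\item[(MV2)] If $[C']$ occurs in $E_i[C]$, then $C'\subset\overline C$.
\item[(MV3)] Let $C_j\subset\overline{\Gr^{\Lambda_j}}\cap S^{\mu_j}$ be MV cycles, for $j=1,2$. Take $(u_1,u_2)=(0,\epsilon)$, and form the closure of $C_1\times C_2\times\{\epsilon\ne0\}$ in $\cS^{(\mu_1,\mu_2)}$. If its scheme-theoretic fibre at $\epsilon=0$ has cycle $\sum_Cm_C\,C$, then the Cartan product of $[C_1]$ and $[C_2]$ in $V(\Lambda_1+\Lambda_2)$ is $\sum_Cm_C[C]$.
\end{itemize}

In \cite{BKK}, property (MV3) is stated in the coordinate ring of a maximal unipotent subgroup. The standard embeddings of the modules $V(\Lambda)$ into this ring respect MV bases and turn Cartan products into products. The closure is taken there in the whole Beilinson--Drinfeld Grassmannian. This gives the same multiplicities, because $\cS^{(\mu_1,\mu_2)}$ is locally closed and contains the generic points of the special fibre. For a lattice description of this family, see \cite{BDK}.

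\subsection{The embedding}

Fix integers $k_r$ and $N$ as in \eqref{eq:uk}, and let $s_r=u_r+k_r$ with $u_r\in R$. We call $(u_r)$ \emph{admissible} if
$$
u_r-u_{r'}+m\in R^\times\qquad\text{for all $r,r'$ and all integers $m$ with }0<|m|\le N .
$$
The choice made in section \ref{sec:introGr} is admissible. We assume admissibility from now on. It implies that $t-u_r+m$ is a unit of $\cO_R$ for $0<|m|\le N$.

Let $A=A_{\bl}$, $\mu^{(r)}=\mu(k_r,\rho^{(r)})$ and $d_i(t)=\prod_{r:\,k_r\ge i}(t-u_r)$. By Proposition \ref{prop:baker}(1), the $\phi_a$ are rational functions, and we may define a lower triangular $N\times N$ matrix $G$ over $\cK_A$ by
$$
G_{ij}=d_i(t)\,\phi_{i-j}(t+i),\qquad i\ge j .
$$

\begin{prop}\label{prop:embed}
The lattice $L=G\,\cO_A^N$ belongs to $\cS^{\bmu}(A)$, and
\begin{equation}\label{eq:sandwich}
\wp\,\cO_A^N\subset L\subset\cO_A^N .
\end{equation}
The resulting morphism $\nu:\Spec A_{\bl}\to\cS^{\bmu}$ is a closed embedding. It commutes with specialization of the parameters.
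\end{prop}

\begin{proof}
By Proposition \ref{prop:baker}(3), $G_{ii}$ is the product of $\prod_r(t-u_r)^{\mu_i^{(r)}}$ and a unit of $\cO_R$. So $L\in\cS^{\bmu}(A)$. Compatibility with specialization is clear from the formula for $G$.

By Proposition \ref{prop:baker}(1), a denominator of $\phi_a(t+i)$ is $\prod_r\prod_{m=0}^{n-1}(t-u_r+i+m-k_r)$. For each $r$, at most one of these factors is a non-unit. That factor is $t-u_r$, and it occurs only if $i\le k_r$. So $G$ has entries in $\cO_A$. By Proposition \ref{prop:baker}(2),
$$
(G^{-1})_{ij}=\phi^*_{i-j}(t+j)\,d_j(t)^{-1}.
$$
The same argument shows that $\phi_a^*(t+j)\prod_{r:\,k_r<j}(t-u_r)$ lies in $\cO_A$. So $\wp\,G^{-1}$ has entries in $\cO_A$. This proves \eqref{eq:sandwich}.

Write $G=D\Psi$, where $D$ is diagonal and $\Psi$ is unitriangular, with $\Psi_{ij}=\psi_{i-j}(t+i)$ for $i>j$. The matrix $D$ is defined over $R$, so it gives an isomorphism $\cS^{\mathbf 0}\simeq\cS^{\bmu}$. Factor $\Psi=\Psi^-h$ as above, and let $B\subset A$ be the $R$-subalgebra generated by the coefficients of $\Psi^-$. To prove that $\nu$ is a closed embedding, we must show that $B=A$. By Lemma \ref{lem:gen} and Proposition \ref{prop:baker}(4), it suffices to show that $\psi_a$ is defined over $B$ for $1\le a\le n$.

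Suppose that $\psi_1,\dots,\psi_{a-1}$ are defined over $B$. Then so are the entries $h_{ij}$ of $h=(\Psi^-)^{-1}\Psi$ with $i-j<a$. For $i-j=a$ we have
$$
\psi_a(t+i)=\Psi^-_{ij}+h_{ij}+\sum_{j<m<i}\Psi^-_{im}h_{mj},\qquad h_{ij}\in\cO_A .
$$
Therefore the polar part of $\psi_a(t+i)$ is defined over $B$ whenever $a<i\le N$.

By \eqref{eq:uk}, the denominator $\chi_{\bl}(\theta-1)$ of $\psi_a$ is a product of factors $\theta-i-u_r$ with $n<i\le N$. Factors with different $i$ are coprime in $R[\theta]$, by admissibility. Since $\psi_a$ vanishes at infinity, it is the sum of its partial fractions, one for each such $i$. After the substitution $\theta=t+i$, the $i$th partial fraction is the polar part of $\psi_a(t+i)$. So $\psi_a$ is defined over $B$.
\end{proof}

\section{Schubert cells}

We prove Theorem \ref{thm:main} for every admissible $(u_r)\in\C^\ell$. The definitions of $\cY$ and $\sfm$ make sense in this generality.

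\subsection{} We begin with the case where no two of the $u_r$ coincide.

\begin{prop}\label{prop:generic}
If the $u_r\in\C$ are pairwise distinct, then $\nu$ restricts to an isomorphism $\Omega_{\bl}\simeq\prod_r\Sch_{k_r,\rho^{(r)}}$, and $e\Delta(\bl)$ has multiplicity one along $\Omega_{\bl}$.
\end{prop}

\begin{proof}
By \eqref{eq:fact} and \eqref{eq:sandwich}, the $r$th component of $\nu$ takes values in the set of lattices $L\in S^{\mu^{(r)}}$ with $t\,\C[[t]]^N\subset L\subset\C[[t]]^N$. This set is $\Sch_{k_r,\rho^{(r)}}$. The product of these cells is irreducible of dimension $n$. Since $\nu$ is a closed embedding and $\dim\Omega_{\bl}=n$, the first claim follows.

Let $I=I(k_r,\rho^{(r)})$. The image in $\C^N$ of a point of $\Sch_{k_r,\rho^{(r)}}$ has a unique basis of the form
$$
\sfb_j+\sum_{i\in I,\ i>j}c_{ij}\sfb_i,\qquad j\notin I .
$$
The $c_{ij}$ are coordinates on the cell, and the differences $i-j$ are the hook lengths of $\rho^{(r)}$. The entry $G_{ij}$ is homogeneous of degree $\ell(i-j)$, hence so is $\nu^*c_{ij}$. Thus $\C[\Omega_{\bl}]$ is a polynomial ring with generators in degrees $\ell\,h(b)$, where $h(b)$ runs over the hook lengths of $\bl$. It is finite over $\C[\h]^W$, whose degrees are $\ell,2\ell,\dots,n\ell$. Comparing Hilbert series, its rank is $n!/\prod_bh(b)=\dim\bl$. This is also the rank of $e\Delta(\bl)$. So the multiplicity is one.
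\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}\label{sec:proof}

By means of $\nu$, we regard $e\Delta(\bl)$ as a coherent sheaf on $\prod_\zeta S^{\mu_\zeta}$. We claim that its cycle is the combination of components of $\cY$ given by the expansion of $\sfm|\bl\rangle$. We use descending induction on the number of distinct values among the $u_r$. Proposition \ref{prop:generic} starts the induction.

Suppose that $u_r=u_{r'}=\zeta$ for some $r\ne r'$. Replace $u_r$ by $\zeta+\epsilon$ and keep the other $u$'s fixed. Let $R$ be obtained from $\C[\epsilon]$ by inverting finitely many polynomials that do not vanish at $0$. Choose these so that the family is admissible, and so that $\zeta+\epsilon-\zeta'$ is a unit for each of the other values $\zeta'$. After translating $t$ by $\zeta$,
$$
\cS^{\bmu}=\cS^{(\mu_\zeta-\mu^{(r)},\,\mu^{(r)})}\times\prod_{\zeta'\ne\zeta}S^{\mu_{\zeta'}},
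$$
where the first factor is the family in (MV3), restricted to $\Spec R$.

Let $\mathcal M$ be the module $e\Delta(\bl)$ over $R$. By Proposition \ref{prop:embed}, it is a coherent sheaf on $\cS^{\bmu}$. It is free of finite rank over $R[\h]^W$. So it is flat over $R$, and every component of its support has dimension $n+1$ and dominates $\Spec R$. Consequently, the cycle of each fibre of $\mathcal M$ is the corresponding fibre of the cycle of $\mathcal M$; see \cite[Lemma A.2.7]{Fu}.

For $\epsilon\ne0$ the map $\sfm$ does not depend on $\epsilon$. Call it $\sfm'$, and write
$$
\sfm'|\bl\rangle=\sum_{C_1,C_3}m_{C_1,C_3}\,[C_1]\otimes[C_2]\otimes[C_3].
$$
Here $C_1$ is an MV cycle at $\zeta$, $C_2=\Sch_{k_r,\rho^{(r)}}$, and $C_3$ is a product of MV cycles at the other values $\zeta'$. By induction, the cycle of $\mathcal M$ and the cycle
$$
\sum_{C_1,C_3}m_{C_1,C_3}\ \overline{C_1\times C_2\times\{\epsilon\ne0\}}\times C_3
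$$
have the same fibre over every $\epsilon\ne0$ in $\Spec R$. All components of both cycles dominate $\Spec R$, so the two cycles are equal. Now take fibres at $\epsilon=0$. By (MV3), this replaces $[C_1]\otimes[C_2]$ by its Cartan product, and hence replaces $\sfm'|\bl\rangle$ by $\sfm|\bl\rangle$. The claim is proved.

It remains to identify $\pi^{-1}(0)$. We have
$$
\Lambda_\zeta-\mu_\zeta=\sum_{u_r=\zeta}\ \sum_{b\in\rho^{(r)}}\alpha_{k_r+\cont(b)} .
$$
So the coefficient of $\alpha_i$ in $\Lambda_\zeta-\mu_\zeta$ is the multiplicity of $\zeta+i$ as a root of $\chi_{\bl}$. Thus $\chi_{\bl}$ and $(\mu_\zeta)$ determine one another. The maps $\nu$ therefore combine to a closed embedding of $\pi^{-1}(0)$ into $\bigsqcup\prod_\zeta S^{\mu_\zeta}$. By Lemma \ref{lem:supp} and the claim, its image is the union of those components of $\cY$ that occur in some $\sfm|\bl\rangle$. The vectors $|\bl\rangle$ span the part of $\cF$ of height $n$, and $\sfm$ is surjective. So every component of $\cY$ occurs. \qed

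\subsection{Wilson's map}\label{sec:wilson}

We compare $\nu$ with the map of \cite{Be}. Let $\ell=1$, $u_1=0$ and $s_1=k$. At a point of $\pi^{-1}(0)$, the pair $(X,Y)$ is the Etingof--Ginzburg pair, and $[X,Y]+1=vw$. Up to the choice of signs, Wilson's Baker function \cite{Wi} is
$$
e^{xy}\det\left(1-(x-X)^{-1}(y-Y)^{-1}\right)=e^{xy}\left(1-w(y-Y)^{-1}(x-X)^{-1}v\right)=y^{-k}K_ke^{xy},
$$
where
$$
K_k=\partial_x^k-\sum_{a,b\ge0}(wY^bX^av)\,x^{-a-1}\partial_x^{k-b-1}.
$$
The space of polynomials attached to this point in \cite{Be} is $\ker K_n$, and $\ker K_k$ is its preimage under $\partial_x^{k-n}$.

Write $(c)_b=c(c+1)\cdots(c+b-1)$. The coefficient $wY^bX^av$ vanishes for $a<b$, and otherwise it equals $w(z'-k)_bX^{a-b}v$, by Proposition \ref{prop:key}. The finite sum $\sum_bw(z'-k)_b/(\theta-k)_{b+1}$ telescopes to $w(\theta-z')^{-1}$. Hence
$$
K_k\,x^{\theta-1}=(\theta-1)\cdots(\theta-k)\sum_{a\ge0}\phi_a(\theta)\,x^{\theta-1-k-a}.
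$$
Put $c_i=\prod_{1\le m\le k,\,m\ne i}(i-m)$. Setting $\theta=i$ gives $x^kK_kx^{i-1}=c_i\sum_jG_{ij}(0)x^{j-1}$, modulo negative powers of $x$. So the image of $L$ in $\C^N$ annihilates $\ker K_k$ under the pairing $\langle x^{i-1},\sfb_j\rangle=c_i\delta_{ij}$. By a dimension count it is the full annihilator. Thus $\nu$ is Wilson's map, written in the dual Grassmannian. For $p\ne0$, the two constructions agree by the compatibility with factorization proved in \cite[Theorem 3.1]{Be}.

\section{Cellular characters}

\subsection{}\label{sec:gaudin} Cellular characters are often defined by means of Gaudin operators \cite{BR,La}. We recall why this agrees with the definition in the introduction. Over $\h^{\reg}$, the Dunkl embedding identifies $H$ with $\C[\h^{\reg}\times\h^*]\rtimes W$. The module $\Delta(\bl)$ becomes $\C[\h^{\reg}]\otimes\bl$, and the linear functions on $\h^*$ act on it by the Gaudin operators. As a sheaf on $\h^{\reg}\times\h^*$, it is the pull-back of $e\Delta(\bl)$ along the \'etale map to $X_{\bs}$. So the multiplicity in $\bl$ of a generic joint eigenvalue of the Gaudin operators is $m_C(\bl)$, where $C$ is the component over which that eigenvalue lies.

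\subsection{The Fock space}

From now on $\bs\in\Z^\ell$, so that there is a single weight $\Lambda=\sum_r\omega_{k_r}$. Give $\cF$ the bilinear form for which the standard basis is orthonormal. Then $E_i$ is adjoint to $F_i$. For a weight basis $\mathcal B$ of $V(\Lambda)$, define vectors $\Gamma_b\in\cF$ by
$$
\sfm(x)=\sum_{b\in\mathcal B}(\Gamma_b,x)\,b .
$$
They form a basis of the submodule of $\cF$ generated by the highest weight vector $|\emptyset\rangle$. Writing $(x:b)$ for the coefficient of $b$ in $x$, we have
\begin{equation}\label{eq:dual}
F_i^{(a)}\Gamma_{b'}=\sum_{b\in\mathcal B}(E_i^{(a)}b:b')\,\Gamma_b .
\end{equation}

Identify the character $\bl$ with the vector $|\bl\rangle$. If $\mathcal B$ is the MV basis, then Theorem \ref{thm:main} says that the $\Gamma_b$ of height $n$ are the cellular characters. We write $\Gamma_C$ for $\Gamma_{[C]}$ in all heights. If $\mathcal B$ is the dual canonical basis at $q=1$, then the $\Gamma_b$ form the canonical basis at $q=1$. Those of height $n$ are the constructible characters of \cite{LM}.

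In \cite{La} the partitions are not transposed, and the Jucys--Murphy eigenvalues $s_r-\cont(b)$ correspond to the charges $-s_r$. The diagram automorphism $i\mapsto-i$ of $\mathfrak{sl}_\infty$ preserves canonical bases and converts that convention into ours.

\begin{proof}[Proof of Theorem \ref{thm:cellular}(1)]
Both the MV basis and the dual canonical basis are perfect; for the latter see \cite[\S5.3]{Ka}. So both have the property stated in (MV1).

Let $\mu$ be a weight of $V(\Lambda)$ with $\langle\mu,\alpha_i\rangle\ge1$. Since $\ell\le2$, $\mu+\alpha_i$ is not a weight. So, in either basis, $E_i^{(a)}$ sends the basis vectors of weight $\mu-a\alpha_i$ to zero or to pairwise distinct basis vectors. By \eqref{eq:dual}, if $b'$ has weight $\mu$, then $F_i^{(a)}\Gamma_{b'}$ is either zero or the vector $\Gamma_b$ with $E_i^{(a)}b=b'$.

Let $C$ be an MV cycle of positive dimension. Choose $i$ with $E_i[C]\ne0$, and let $a$ be maximal with $E_i^a[C]\ne0$. The weight $\mu$ of $[C']=E_i^{(a)}[C]$ satisfies $\langle\mu,\alpha_i\rangle\ge a\ge1$, by the representation theory of $\mathfrak{sl}_2$. So $\Gamma_C=F_i^{(a)}\Gamma_{C'}$. By induction on height, $\Gamma_{C'}$ is a canonical basis vector. The previous paragraph, applied to the dual canonical basis, shows that $\Gamma_C$ is one too. Both families are bases of the same space, so they coincide.
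\end{proof}

\subsection{Weyl groups}

\begin{proof}[Proof of Corollary \ref{cor:BD}]
In type $\mathbf B_n$ we have $\ell=2$. The ratio of the parameter on sign changes to the parameter on transpositions is $s_1-s_2$. If this ratio is not an integer, then the cellular characters are the irreducible characters, by Theorem \ref{thm:main}. So are Lusztig's constructible characters \cite[Chapter 22]{Lu3}. If the ratio is an integer, we combine Theorem \ref{thm:cellular}(1) with \cite[Theorem 10]{LM}, which identifies the canonical basis vectors of height $n$ with Lusztig's constructible characters.

The Gaudin operators of $\mathbf D_n$ are those of $\mathbf B_n$ at $s_1=s_2$. So each joint eigenvalue has the same multiplicity in $\bl$ and in its restriction to $\mathbf D_n$. A bipartition $(\lambda,\lambda)$ is the only one of its weight, and is itself a cellular character of $\mathbf B_n$. Its eigenvalues are therefore simple and occur in no other bipartition. So each of the two constituents of its restriction is a cellular character of $\mathbf D_n$.

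Every other $\Gamma_C$ involves only bipartitions $(\lambda,\lambda')$ with $\lambda\ne\lambda'$. These restrict irreducibly, and $(\lambda,\lambda')$ and $(\lambda',\lambda)$ have the same restriction. The corresponding cellular character of $\mathbf D_n$ is thus half the restriction of $\Gamma_C$. The characters obtained in these two ways from the canonical basis of $V(2\omega_k)$ are the constructible characters of $\mathbf D_n$; see \cite[\S4]{LM}.

Finally, at equal parameters the constructible characters of a Weyl group are the characters of its left cells \cite{Lu1}.
\end{proof}

\section{Torus fixed points and monomials}

In this section we prove Theorem \ref{thm:cellular}(2). We first show that certain monomials in the $F_i$ send $|\emptyset\rangle$ to a single vector $\Gamma_C$. We then exhibit such a monomial that does not give a canonical basis vector.

\subsection{Loop rotation}

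Let $c\in\C^\times$ act on $\Gr$ by $t\mapsto ct$. The fixed locus is the union of the orbits $\GL_N\cdot t^\mu$. The variety $\Gr^\mu$ consists of the points whose limit as $c\to0$ lies in $\GL_N\cdot t^\mu$. Let $G_1$ be the kernel of the evaluation map $\GL_N(\C[t^{-1}])\to\GL_N$ at $t=\infty$. If $L$ is a fixed point, then $G_1L$ is the set of points that tend to $L$ as $c\to\infty$. We shall also use the equality
\begin{equation}\label{eq:NP}
\Gr^\mu\cap S^\mu=U^-(\C[[t]])\,t^\mu,
\end{equation}
which holds for every $\mu\in\Z^N$; see \cite[Lemme 5.2]{NP}.

Let $\Sigma\subset\Gr$ be a reduced projective subscheme, stable under $\C^\times$. We call a fixed point $L\in\Sigma$ \emph{attractive in $\Sigma$} if $\Sigma\cap G_1L=\{L\}$.

\begin{lem}\label{lem:attr}
Let $L\in\GL_N\cdot t^\mu$ be attractive in $\Sigma$. Then $L$ has an open neighbourhood $\mathcal U$ in $\Sigma$ such that $\mathcal U\subset\Gr^\mu$, and such that the limit as $c\to0$ of each point of $\mathcal U$ is attractive in $\Sigma$.
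\end{lem}

\begin{proof}
The action on $\Sigma$ is linearizable. So $L$ has a stable affine neighbourhood $\mathcal U=\Spec B$ whose fixed points all lie in $\GL_N\cdot t^\mu$. Grade $B$ so that $g\in B_d$ if $g(c\cdot y)=c^dg(y)$. Let $\mathfrak m\subset B_0$ be the ideal of $L$.

Every point in the zero set of $\mathfrak mB$ has $L$ in its orbit closure. As $L$ is attractive, such a point tends to $L$ as $c\to0$. So $B_{<0}$ lies in the radical of $\mathfrak mB$. Since $B_{\le0}$ is finitely generated, $B_{-d}=\mathfrak mB_{-d}$ for $d\gg0$. By Nakayama's lemma, these modules vanish after localizing at $\mathfrak m$. As $B$ is reduced, so does $B_{<0}$. After inverting an element of $B_0\setminus\mathfrak m$, we may assume that $B_{<0}=0$.

Now every point of $\mathcal U$ has a limit in $\mathcal U$ as $c\to0$, so $\mathcal U\subset\Gr^\mu$. A point of $\Sigma$ that tends to a point of $\mathcal U$ as $c\to\infty$ lies in $\mathcal U$. The ideal $B_{>0}$ vanishes there, so that point is fixed. Hence all fixed points of $\mathcal U$ are attractive in $\Sigma$.
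\end{proof}

For a lattice $L=g\,\C[[t]]^N$, let $\delta_m(L)$ be the least valuation of an $m\times m$ minor in the first $m$ rows of $g$. Put $M_m=\mu_1+\dots+\mu_m$. Then $S^\mu$ is defined by the conditions $\delta_m=M_m$. Its closure is defined by $\delta_m\ge M_m$, with equality for $m=N$.

\begin{lem}\label{lem:plucker}
If $\mu_i>\mu_{i+1}$, then $G_1t^\mu\cap\overline{S^{\sigma_i\mu}}\subset S^\mu$.
\end{lem}

\begin{proof}
Let $g\in G_1t^\mu$ be a matrix that represents a point of the intersection. Its leading principal minor $D_m$ lies in $t^{M_m}(1+t^{-1}\C[t^{-1}])$. For $m\ne i$ we have $\delta_m\ge M_m$, so $D_m=t^{M_m}$ and $\delta_m=M_m$.

Let $D'$ be the minor with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$. It lies in $t^{M_{i-1}+\mu_{i+1}-1}\C[t^{-1}]$, and its valuation is at least $M_{i-1}+\mu_{i+1}$. So $D'=0$. The Desnanot--Jacobi identity now shows that $D_i$ divides $D_{i-1}D_{i+1}$ in $\C[t^{\pm1}]$. Hence $D_i=t^{M_i}$.

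Let $J_m\subset\C^N$ be the limit at $t=0$ of the span of the first $m$ rows of $g$. Its non-zero Pl\"ucker coordinates correspond to the minors of least valuation. So $J_{i\pm1}$ projects isomorphically onto the first $i\pm1$ coordinates. Since $J_{i-1}\subset J_i\subset J_{i+1}$, one of $D_i$ and $D'$ has valuation $\delta_i$. It must be $D_i$, and so $\delta_i=M_i$.
\end{proof}

\subsection{Monomials}

\begin{prop}\label{prop:monomial}
Let $\beta_0\in\Z^N$, and let $i_1,\dots,i_m$ be a sequence of indices. Put $\beta_j=\sigma_{i_j}\beta_{j-1}$ and $a_j=\langle\beta_{j-1},\alpha_{i_j}\rangle$, and assume that $a_j>0$ for all $j$. Then
$$
F_{i_m}^{(a_m)}\cdots F_{i_1}^{(a_1)}|\emptyset\rangle
$$
is either zero or equal to $\Gamma_C$ for a single MV cycle $C$.
\end{prop}

The weight $\beta_0$ need not be dominant, and it is not assumed to be related to $\Lambda$.

\begin{proof}
For an MV cycle $C$ of $V(\Lambda)$, put $\widetilde C=t^{\beta_0-\Lambda}\,\overline C$. Put
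$$
\Sigma_j=\left(t^{\beta_0-\Lambda}\,\overline{\Gr^\Lambda}\right)\cap\overline{S^{\beta_j}} .
$$
These varieties are stable under loop rotation and under the diagonal torus. Assume that the vector in the statement is non-zero. We prove by induction on $j$ that $F_{i_j}^{(a_j)}\cdots F_{i_1}^{(a_1)}|\emptyset\rangle=\Gamma_{C_j}$ for some $C_j$, and that $\widetilde C_j$ contains a point $L_j\in U^-\cdot t^{\beta_j}$ that is attractive in $\Sigma_j$. For $j=0$ this holds because $\Sigma_0=\{t^{\beta_0}\}$.

Let $j\ge1$, $i=i_j$ and $a=a_j$. The group $U^-$ normalizes $G_1$ and preserves the semi-infinite orbits. So Lemma \ref{lem:plucker} gives
$$
\Sigma_j\cap G_1L_{j-1}=\Sigma_{j-1}\cap G_1L_{j-1}=\{L_{j-1}\}.
$$
Thus $L_{j-1}$ is also attractive in $\Sigma_j$. Let $\mathcal U\subset\Sigma_j\cap\Gr^{\beta_0}$ be the neighbourhood given by Lemma \ref{lem:attr}.

Let $C$ be any MV cycle such that $[C_{j-1}]$ occurs in $E_i^{(a)}[C]$. Then $\widetilde C\subset\Sigma_j$, and $L_{j-1}\in\widetilde C$ by (MV2). So $\widetilde C\cap\mathcal U$ is dense in $\widetilde C$, and hence $\widetilde C\subset\overline{\Gr^{\beta_0}}$.

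We claim that $E_i^{a+1}[C]=0$. If not, then (MV2) shows that $\widetilde C$ meets $S^{\beta'}$, where $\beta'=\beta_{j-1}+\alpha_i$. Being closed and stable under the torus, $\widetilde C$ then contains $t^{\beta'}$. So $\beta'$ lies in the convex hull of $\s_N\beta_0$. This is impossible, because $|\beta'|^2=|\beta_0|^2+2a+2$.

By (MV1), we conclude that $E_i^{(a)}[C]=[C_{j-1}]$ and that $C$ is unique. Call it $C_j$. By \eqref{eq:dual}, $F_i^{(a)}\Gamma_{C_{j-1}}=\Gamma_{C_j}$.

Finally, choose a point in the dense subset $\widetilde C_j\cap\mathcal U\cap S^{\beta_j}$ of $\widetilde C_j$. Let $L_j\in\widetilde C_j$ be its limit as $c\to0$. Since $\Gr^{\beta_0}=\Gr^{\beta_j}$, equation \eqref{eq:NP} shows that $L_j\in U^-\cdot t^{\beta_j}$. It is attractive in $\Sigma_j$ by Lemma \ref{lem:attr}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:cellular}(2)}

Shift the numbering of the coordinates of $\C^N$ so that $(k_1,k_2,k_3)=(6,4,4)$. First let $n=36$. Put
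$$
\Theta_m=F_{m+5}F_{m+4}F_{m+3}F_{m+2}F_{m+1}^{(2)}F_m^{(2)},\qquad
\Theta=\Theta_1\Theta_2\Theta_3\Theta_4\cdot F_6F_7F_5F_6 .
$$
This monomial has degree $36$. It satisfies the hypothesis of Proposition \ref{prop:monomial} for any $\beta_0$ whose coordinates $1,\dots,10$ are
$$
(2,2,2,2,1,1,0,0,1,1).
$$
Indeed, the first four reflections produce $(2,2,2,2,0,0,1,1,1,1)$, and each $\Theta_m$ then moves a $2$ past two $0$'s and four $1$'s. So $\Theta|\emptyset\rangle$ is zero or a cellular character.

We now apply $\Theta$ in the $q$-deformation of $\cF$, using the coproduct $F_i\mapsto F_i\otimes1+K_i\otimes F_i$. The choice of coproduct does not affect the canonical basis at $q=1$. With this choice, each canonical basis vector is congruent modulo $q$ to a single standard basis vector.

Encode a standard basis vector by the sets $P_i\subset\{1,\dots,\ell\}$, where $r\in P_i$ if $\sfb_i$ occurs in the $r$th wedge. The operator $F_i^{(a)}$ acts as a sum over the subsets $S\subset P_i\setminus P_{i+1}$ of size $a$. The term for $S$ moves $S$ from $P_i$ to $P_{i+1}$. Its coefficient is $q$ to the power
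$$
\iota(P_i\setminus S,S)-\iota(P_{i+1},S),\qquad\text{where}\quad\iota(P,S)=\#\{(r',r)\in P\times S\mid r'<r\}.
$$
We shall move only the elements $1,2,3$. Larger elements then have no effect on the exponents, so we omit them from the notation. After applying $F_6F_7F_5F_6$, moving the element $1$ each time, we reach
$$
(P_1,\dots,P_{10})=(123,123,123,123,\emptyset,\emptyset,1,1,\emptyset,\emptyset)
$$
with exponent $0$. The table gives two ways to continue. In each row, the six sets $S$ are listed in the order in which they are moved.
$$
\begin{array}{c|l|l|l}
 & \text{sets moved} & \text{exponents} & \text{resulting }(P_1,\dots,P_{10})\\ \hline
\Theta_4 & 12,12,2,2,1,1 & 0,0,0,0,0,0 & (123,123,123,3,\emptyset,1,1,2,\emptyset,1)\\
\Theta_3 & 12,12,2,2,1,1 & 0,0,0,0,0,0 & (123,123,3,3,1,1,2,2,1,1)\\
\Theta_2 & 12,12,2,2,1,1 & 0,0,0,0,0,0 & (123,3,3,13,1,2,2,12,1,1)\\
\Theta_1 & 12,12,2,2,1,1 & 0,0,0,0,0,0 & (3,3,13,13,2,2,12,12,1,1)\\ \hline
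\Theta_4 & 23,23,2,2,1,1 & 2,0,-1,0,0,0 & (123,123,123,1,\emptyset,3,1,2,\emptyset,1)\\
\Theta_3 & 23,12,1,3,1,1 & 0,0,0,0,0,0 & (123,123,1,3,2,1,3,2,1,1)\\
\Theta_2 & 23,12,3,2,1,3 & 0,0,1,-1,0,0 & (123,1,3,12,3,2,1,23,1,1)\\
\Theta_1 & 23,12,3,1,3,2 & 0,0,0,0,0,-1 & (1,3,12,23,1,3,12,23,1,1)
\end{array}
$$
In both cases the exponents sum to zero, and the two final vectors are different. All coefficients lie in $\N[q^{\pm1}]$, so nothing cancels. Hence two standard basis vectors occur in $\Theta|\emptyset\rangle$ with non-zero constant term. In particular, $\Theta|\emptyset\rangle$ is not a canonical basis vector, and it is non-zero at $q=1$.

By Lusztig's positivity theorem \cite[Theorem 14.4.13]{Lu2}, $\Theta|\emptyset\rangle$ is a combination of canonical basis vectors with coefficients in $\N[q^{\pm1}]$. These coefficients are invariant under $q\mapsto q^{-1}$. So their values at $q=1$ sum to at least $2$. The cellular character $\Theta|\emptyset\rangle$ is therefore a sum of at least two constructible characters. As the constructible characters are linearly independent, it is not one of them.

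For $n>36$, extend $\beta_0$ to the right by $1$'s and replace $\Theta$ by $F_{n-27}\cdots F_{11}F_{10}\,\Theta$. In both halves of the table, continue by moving the element $1$. Each such move has exponent $0$, so the same argument applies. \qed

\end{document}
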